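\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{theorem}[subsubsection]{Theorem}
\newtheorem{proposition}[subsubsection]{Proposition}
\newtheorem{lemma}[subsubsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsubsection]{Definition}
\newtheorem{remarks}[subsubsection]{Remarks}

\newcommand{\C}{{\mathbb C}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\lc}{{\mathcal C}}
\newcommand{\p}{\partial}
\newcommand{\op}{\operatorname}
\newcommand{\Gr}{\op{Graph}}

\begin{document}
\title{Torsion in Fixed Point Floer Theory\\ and\\ the Symplectic s-Cobordism Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Fukaya's symplectic s-cobordism conjecture predicts that a symplectomorphism with vanishing Floer homology and vanishing Whitehead torsion is hamiltonian isotopic to one without fixed points. We disprove this in every even dimension $\geq 12$. In our examples the manifold is projective and the action functional is single valued on each Nielsen class containing a fixed point. The Floer complex of each such class, over the full group ring, is one cancelling pair of generators. Yet the number of fixed points surviving all hamiltonian isotopies can be arbitrarily large. The obstruction is the derivative of the torsion along an odd cohomology class of the twisted loop space, and it can be placed in moduli spaces of arbitrarily high dimension.

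We also show that the Whitehead torsion is a genuine obstruction on closed manifolds: every unit of $\Z[\Z/m]$, $m$ odd, occurs as the Floer differential of a symplectomorphism. When the unit is nontrivial, the Reidemeister torsion forces fixed points, although the Floer homology vanishes for all local coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}
This paper concerns symplectomorphisms of closed manifolds whose Floer homology is zero. We ask whether the torsion of the Floer complex can then detect fixed points, and whether it always detects those which cannot be removed. The answers are yes and no, respectively.

\subsection{Background and Motivations}
\subsubsection{The conjecture.}
In high dimensions, the critical points of a Morse function on a cobordism can all be cancelled if both ends are homotopy equivalent to it and the Whitehead torsion vanishes \cite{Mi}. Fukaya \cite{Fu} proposed a Floer-theoretic analog. In the form recorded by Lee \cite[\S1.1, \S2.3]{L}, its fixed point version reads:
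\begin{quote}
{\it If the Floer homology and the Whitehead torsion of the Floer complex of a symplectomorphism $f$ vanish, then $f$ is hamiltonian isotopic to a symplectomorphism without fixed points.}
\end{quote}
There is a companion statement for lagrangian intersections, which is not our subject.

\subsubsection{Earlier work on torsion.}
Eliashberg and Gromov \cite{EG2} and M.~Sullivan \cite{Su} constructed torsion invariants for lagrangian intersections, with nontrivial examples in which the lagrangians are noncompact. For symplectomorphisms, Lee \cite{L} proved that the Reidemeister torsion $\tau_F$ of the Floer--Novikov complex becomes an invariant $I_F=\tau_F\zeta_F$ after multiplication by a zeta function counting tori; see also Burghelea and Haller \cite{BH}. Lee deduced that a nontrivial leading term forces a fixed point, and pointed out that closed manifolds with interesting torsion are hard to find. Later, Abouzaid and Kragh \cite{AK} and Kim \cite{Ki} used Floer-theoretic torsion to study the simple homotopy types of exact lagrangians. On the side of sharpness, Cotton-Clay \cite{Co} obtained sharp Floer-theoretic fixed point bounds for mapping classes of surfaces.

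We know of no earlier symplectomorphism of a closed manifold whose fixed points are forced by torsion and by no twisted Floer homology. Nor do we know of an earlier counterexample to the statement above. Theorems \ref{thm:B} and \ref{thm:A} supply these.

\subsection{The Method}
\subsubsection{A new obstruction.}
Suppose that $x,y$ are the only generators of an exact Floer complex, and that $\p x=\pm y$. If $c_1\neq0$, the complex need not be $\Z$-graded. Then $x$ and $y$ may also be joined by a family of flow lines of odd index $d>1$, which has no counterpart in Morse theory. This family has the same energy as the index one flow lines, and it sweeps out a $d$-cycle in the loop space. When two generators actually cancel, the flow lines between them shrink to a point, so the cycle is trivial. We convert this observation into an invariant by deforming the differential over $\C[\varepsilon]/(\varepsilon^2)$ and taking the torsion.

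Higher dimensional moduli spaces were used to twist Floer complexes by Barraud and Cornea \cite{BC}, and our deformation is a first order version of the bulk deformations of \cite{FOOO}. The invariance proof uses the action filtration in the manner of \cite{AK}.

\subsubsection{Producing symplectomorphisms.}
The main task is to realize such a configuration on a closed manifold, with no other fixed points. We compose a fixed point free symplectomorphism $g$ of order three with a Dehn twist along a lagrangian sphere or lens space $L$. Seidel's exact sequence \cite{Se} suggests that the Floer theory of the composition is that of the pair $(g^{-1}L,L)$. We need this at the level of moduli spaces, and prove it in the cases at hand. The proof uses the fact, exploited by Mak and Wu \cite{MW}, that the graph of a Dehn twist is close to $L\times L$ away from the diagonal.

The intersection of $L$ with $g^{-1}L$ can be designed freely inside a Weinstein domain. We then embed this domain equivariantly into a subvariety of an abelian variety on which $g$ acts freely. Embedding Stein domains into projective manifolds by algebraic approximation is an idea of Lisca and Mati\'c \cite{LM}.

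\subsubsection{Outline.}
Section 2 states the results. Section 3 constructs the invariant and collects the local Floer theory that we need. Section 4 turns a local pair of lagrangians into a symplectomorphism of a closed manifold. Sections 5 and 6 construct the two local pairs and complete the proofs.

\subsection{Notation and Conventions}
\begin{itemize}\itemsep -1pt
\item $\bar M$ is $M$ with the opposite symplectic form, and $\Delta\subset M\times\bar M$ is the diagonal.
\item $J$ denotes a family $\{J_t\}_{t\in[0,1]}$ of compatible almost complex structures. A {\em strip} is a nonconstant finite energy solution $u(s,t)$ of Floer's equation on $\R\times[0,1]$ with lagrangian boundary conditions. Its {\em slices} are the paths $u(s,\cdot)$. Its {\em index} is the expected dimension of the moduli space before dividing by translation.
\item Conventions are such that strips between $\Gr(dh)$ and the zero section run in the direction of decreasing $h$.
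\item $m\geq1$ is odd, $G=\Z/m$, and $\Gamma=G\times\Z/3$. A generator of $\Z/3$ is denoted by $g$. If $m>1$ then $n$ is odd, and $G$ acts on $S^n\subset\C^{(n+1)/2}$ by scalars. Thus $G$ always acts freely on $S^n$.
\end{itemize}

\section{Statements of Main Results.}
\subsection{The Floer Complex of a Nielsen Class}
Let $(M,\omega)$ be closed, with $\omega$ vanishing on $\pi_2(M)$, and let $f$ be a symplectomorphism. A {\em Nielsen class} of $f$ is a component $\lc$ of the space of paths $\gamma:[0,1]\to M$ with $\gamma(1)=f(\gamma(0))$. Fixed points are the constant paths. An isotopy of $f$ carries its Nielsen classes along. We call $\lc$ {\em exact} if every loop in $\lc$ has zero symplectic area.

Folding a path at its midpoint identifies $\lc$ with a component of the space of paths from $\Gr f$ to $\Delta$ in $M\times\bar M$. We use the Floer theory of this pair \cite{F1}. Both lagrangians are oriented, and relatively spin with background class $w_2(TM)$ pulled back from the first factor. This orients the moduli spaces \cite{FOOO}. There are no nonconstant holomorphic spheres or discs.

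If $\lc$ is exact and its fixed points are nondegenerate, a regular $J$ gives a $\Z/2$-graded complex $CF(f,\lc)$ of free $\Z[\pi_1\lc]$-modules, with one basis element for each fixed point. If it is contractible, then the Floer homology of $\lc$ vanishes for every local system, and the {\em Whitehead torsion} is its class in $\op{Wh}(\pi_1\lc)$. The Reidemeister torsion $\tau_F$ of \cite{L} is an abelian specialization of this class. An exact class contains no closed Floer orbits, so $\zeta_F=1$ and $I_F=\tau_F$.

\subsection{Statement of the Main Results}
\begin{theorem}\label{thm:A}
Let $d\equiv3\pmod 4$ be positive, let $n\geq2d$, and let $m\geq 1$ be odd, with $m=1$ if $n$ is even. There is a projective K\"ahler manifold $(M,\omega)$ of real dimension $2n$, with $\omega|_{\pi_2(M)}=0$, and a symplectomorphism $f$ of $M$ with the following properties.

(a) $f$ has exactly $2m$ fixed points. They are nondegenerate, and lie two by two in $m$ exact Nielsen classes.

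(b) For a suitable regular $J$, the Floer complex of each of these classes $\lc$ is
\[
\Z[\pi_1\lc]\stackrel{\op{id}}{\longrightarrow}\Z[\pi_1\lc],
\]
and there are no strips of index $2,3,\ldots,d-1$. In particular, the Floer homology of $f$ vanishes for all local coefficients, and its Whitehead torsion is trivial.

(c) Every symplectomorphism hamiltonian isotopic to $f$ has at least $m$ fixed points, and at least $2m$ if they are nondegenerate.
\end{theorem}

Taking $d=3$, we see that the symplectic s-cobordism conjecture fails for symplectomorphisms in all even dimensions $\geq12$. The torsion is nevertheless a real obstruction:

\begin{theorem}\label{thm:B}
Let $n\geq7$ and $m$ be odd, and let $v$ be a unit of $\Z[G]$. There is a projective K\"ahler manifold $(M,\omega)$ of real dimension $2n$, with $\omega|_{\pi_2(M)}=0$, and a symplectomorphism $f$ satisfying (a) above, with the following properties. For each of the $m$ classes $\lc$, the group $G$ is a retract of $\pi_1\lc$, and for a suitable regular $J$ the Floer complex is
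\[
\Z[\pi_1\lc]\stackrel{v}{\longrightarrow}\Z[\pi_1\lc].
\]
Thus the Floer homology of $f$ vanishes for all local coefficients. If $v\notin\pm G$, then the torsion is nontrivial and (c) above holds.
\end{theorem}

For example, one may take $m=5$ and $v=t+t^{-1}-1$, where $t$ generates $G$.

\begin{remarks}
(a) Since $d$ is arbitrary in Theorem \ref{thm:A}, the conjecture cannot be repaired by adding obstructions read off from higher moduli spaces of bounded dimension.

(b) Our obstruction vanishes when the Floer complex is $\Z$-graded. We do not settle the conjecture under that additional hypothesis, nor in dimensions below $12$.
\end{remarks}

\section{A First Order Deformation of the Torsion.}
\subsection{The Invariant}
Let $\lc$ be an exact Nielsen class of $f$. Fix a character $\chi:\pi_1\lc\to U(1)$, an odd $d\geq3$, and a smooth map $e:\lc\to S^d$. Let $R=\C[\varepsilon]/(\varepsilon^2)$.

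\subsubsection{The deformed complex.}
We represent hamiltonian isotopies of $f$ by hamiltonians $H$ on $M\times\bar M$. The generators are then the chords of $H$ from $\Gr f$ to $\Delta$ which lie in $\lc$. Let $(H,J)$ be regular. Let $\theta\in S^d$ differ from the values of $e$ at the generators, and be a regular value of $u\mapsto e(u(0,\cdot))$ on all moduli spaces. Almost every $\theta$ qualifies.

Let $\p_0$ be the Floer differential twisted by $\chi$. Let $\p_1$ count, with the same weights, the strips $u$ of index $d$ with $e(u(0,\cdot))=\theta$. Both operators are odd.

The strips of index $d+1$ satisfying this constraint form a 1-manifold. Along an end of it the marked slice cannot converge to a generator. So the ends correspond to broken strips with one piece of index $1$ and one constrained piece of index $d$. With the usual signs, this gives $\p_0\p_1+\p_1\p_0=0$. Hence
\[
D=\p_0+\varepsilon\p_1
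\]
is a differential on the free $R$-module spanned by the generators. If this based complex is acyclic, its torsion lies in $R^\times/\pm\chi(\pi_1\lc)$. We write it as $\tau_0(1+\varepsilon\tau_1)$. The numbers $|\tau_0|>0$ and $\tau_1\in\C$ are well defined.

\begin{proposition}\label{prop:inv}
Suppose that $f$ is hamiltonian isotopic to a symplectomorphism with no fixed point in $\lc$, and let $(H,J)$ be regular. Then for almost every $\theta$ the deformed complex is acyclic, $|\tau_0|=1$, and $\tau_1=0$.
\end{proposition}
\begin{proof}
Join $(H,J)$ to data without generators by a generic path $(H^\lambda,J^\lambda)$. The chords of all the $H^\lambda$ form a compact 1-manifold $Z$, and each $H^\lambda$ has finitely many. The compact set $e(Z)$ has measure zero. It therefore suffices to treat almost every $\theta$ in a closed ball $B$ disjoint from $e(Z)$. By compactness of the path, it suffices to compare two regular data close to a given, possibly degenerate, $(H^\lambda,J^\lambda)$.

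Join them by a small regular homotopy. Let $\Phi_0$ be the continuation map. Let $\Phi_1$ count the pairs $(u,s)$, where $u$ is a continuation solution of index $d-1$ and $e(u(s,\cdot))=\theta$. The ends of the space of such pairs of index $d$ show that $\Phi=\Phi_0+\varepsilon\Phi_1$ is a chain map.

The actions of the generators cluster about the finitely many action values of $H^\lambda$. If the data are close enough, this filters the cone of $\Phi$. The solutions contributing to the associated graded complex have arbitrarily small energy. By Gromov compactness, all slices of such a solution lie near a single chord $z$ of $H^\lambda$. Near $z$ the local system is trivial and $e$ avoids $B$.

The associated graded complex is thus a sum of complexes $C_z\otimes_\Z R$, where $C_z$ is the cone of a local continuation map defined over $\Z$. The same confinement applies to the reverse continuation map and to the usual chain homotopies. So $C_z$ is acyclic over $\Z$, and its torsion is $\pm1$. Hence the cone of $\Phi$ is acyclic with torsion in $\pm\chi(\pi_1\lc)$. The proposition follows from the multiplicativity of torsion.
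\end{proof}

\subsection{Local Floer Theory}\label{sec:local}
Let $\Lambda_0,\Lambda_1$ be properly embedded lagrangians in a possibly open symplectic manifold $O$, with compact intersection $K$. Fix $J_0$ and a metric. The following standard fact (cf.\ \cite{P}) will be applied to lagrangians which degenerate outside $O$, so we give a proof that uses only $O$.

\begin{lemma}\label{lem:conf}
For each small $\rho>0$ there are $\hbar>0$ and a $C^\infty_{loc}(O)$-neighborhood of $(\Lambda_0,\Lambda_1,J_0)$ with the following property. Take data in this neighborhood, extended in any way to a larger manifold, and a strip of energy $<\hbar$ with an end within $\rho/2$ of $K$. Then all its slices have length $<\rho$ and lie within $\rho$ of $K$.
\end{lemma}
\begin{proof}
Otherwise there are data converging on $O$ and strips $u_\nu$ with energy tending to $0$ which violate the conclusion. Translate $u_\nu$ so that, coming from the given end, it first fails at $s=0$. This slice lies in the closed $\rho$-neighborhood of $K$.

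Let $z\in\{0\}\times[0,1]$, and take $\eta\ll r_0\ll\rho$. By the length--area argument, some circle about $z$ of radius in $(\eta^2,\eta)$, intersected with the strip, has image of length $o(1)$. The graph of $u_\nu$ over the enclosed region is holomorphic for $i\oplus J_t$, and has area at most $\pi\eta^2+o(1)$. Apply the monotonicity lemma to this graph in balls of radius $r_0$. It shows that no point of the region is mapped into the $2\rho$-neighborhood of $K$ at distance more than $r_0$ from the image of the circle. By connectedness, the whole region is mapped within $3r_0$ of $u_\nu(z)$.

The mean value inequality now gives $du_\nu(z)\to0$, uniformly in $z$. So a subsequence of the slices converges in $C^1$ to a point of $K$, a contradiction.
\end{proof}

\subsubsection{Local strips.}
We call the strips in the lemma {\em local}. Suppose that $K$ is a finite complex, and let $r$ retract a neighborhood onto it. The slices of a local strip can be contracted, within $O$, to standard short paths at the points $r(u(s,1))$. So the index and area of the strip depend only on the homotopy class of the path $s\mapsto r(u(s,1))$ in $K$, which we call its {\em class}. If the local strips of a given class and index $d$ are regular and form a compact space modulo translation, then the map $u\mapsto r(u(0,1))$ defines their {\em swept class} in $H_d(K;\Z)$.

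Changing the relative spin structure multiplies the signs by a character $\pi_1K\to\{\pm1\}$. This affects none of our assertions.

For small hamiltonian perturbations, the local strips define the local Floer homology of $K$. It is independent of the perturbation \cite{P}.

\subsubsection{Floer's correspondence.}\label{sec:floer}
We use the following theorem of Floer \cite{F2}. Let $h$ be a $C^2$-small Morse function on a closed riemannian manifold. Then there is a $J$ on the cotangent bundle, depending smoothly on $h$ and the metric, for which restriction to the zero section is a bijection from the strips between $\Gr(dh)$ and the zero section to the gradient lines of $h$. The strips are regular in the Morse--Smale case, and the signs agree up to a sign character. Dilating the fibers removes the smallness hypothesis for any compact family of functions. By Lemma \ref{lem:conf}, the theorem applies to local strips over an open manifold: extend $h$ from a neighborhood of $K$ to a closed manifold.

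\section{From Lagrangian Pairs to Symplectomorphisms.}
\subsection{Blocks}
\begin{definition}\label{def:block}
A {\em block} of dimension $2n$, $n\geq3$, consists of:
\begin{enumerate}\itemsep -1pt
\item a Weinstein domain $U$ and compact connected lagrangians $V,V'\subset U$ whose boundaries lie in $\p U$ and are disjoint. Near $\p U$ both are tangent to the Liouville field. The set $K=V\cap V'$ is a nonempty connected piecewise smooth finite complex;
\item a principal $G$-cover of $U$, and disjoint equivariant embeddings into $S^n$ of the induced covers of $V$ and $V'$;
\item a hamiltonian isotopy $V'_s$ of $V'=V'_0$, supported in the interior of $U$, such that for small $s>0$ the lagrangians $V$ and $V'_s$ meet transversely in exactly two points $x,y$.
\end{enumerate}
\end{definition}

\subsubsection{Closing up the lagrangians.}\label{sec:close}
By item 2, we may regard $V$ and $V'$ as disjoint subsets of $S^n/G$. Let $Y$ be the complement of their interiors, and choose a handle decomposition of $Y$ relative to $\p Y=\p V\sqcup\p V'$. For each $j$-handle in turn, attach a Weinstein $j$-handle along the corresponding sphere in the legendrian boundary, with the complexified framing. The lagrangian extends across the handle as $D^j\times D^{n-j}$ (cf.\ \cite{EGL}). We obtain a Weinstein domain $W$ which retracts onto $U\cup Y$. It contains an immersed lagrangian $S^n/G$ whose two sheets meet along $K$.

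The $G$-covers of $U$ and $Y$ glue to a $G$-cover of $W$. There is also a $\Z/3$-cover, made of copies $U_i,Y_i$ ($i\in\Z/3$), in which $Y_i$ is attached to $\p V_i$ and $\p V'_{i+1}$. Let $\tilde W$ be the resulting connected $\Gamma$-cover. The preimage of $V_i\cup Y_i\cup V'_{i+1}$ is an embedded lagrangian sphere $L_i\subset\tilde W$, on which $G$ acts linearly. Moreover, $gL_i=L_{i+1}$, and $L_0\cap L_{-1}$ is the preimage of $K\subset U_0$.

\subsection{Closing up the Ambient Manifold}
Besides Cartan's Theorem B and Grauert's Oka principle for vector bundles, we need three results.
\begin{description}\itemsep -1pt
\item[(S1)] The completion of a Weinstein domain has a Stein complex structure such that, for every exhausting strictly plurisubharmonic function with complete gradient, the associated K\"ahler form is isotopic to the given symplectic form \cite[Chapters 11, 13]{CE}, \cite{EG1}.
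\item[(S2)] A relatively compact Runge domain in a Stein manifold is biholomorphic to a Runge domain in $Z\setminus D$, where $Z$ is a projective manifold and $D$ is an ample divisor (Stout; see \cite[Theorems 1.6, 1.8]{DLS}).
\item[(S3)] A generic $PGL$-translate of a smooth subvariety of $\PP^N$ is transverse to a given morphism from a smooth complex variety \cite{Kl}.
\end{description}

\begin{proposition}\label{prop:emb}
Let $\tilde W$ be a connected $\Gamma$-cover of a Weinstein domain $W$ of dimension $2n$. There are a unitary representation $E$ of $\Gamma$, an abelian variety $A$ which is the quotient of $E$ by an invariant lattice, and a smooth connected invariant subvariety $\tilde M\subset A$ of complex dimension $n$, such that:

(a) $\Gamma$ acts freely on $\tilde M$;

(b) $\tilde W$ embeds equivariantly and symplectically into $\tilde M$, with the form restricted from the flat form on $A$. Its image lies in a ball $B\subset E$ centered at $0$ whose closure embeds into $A$.
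\end{proposition}
\begin{proof}
Let $S$ be the completion of $W$, made Stein by (S1), and let $\tilde S$ be its cover. The $\Gamma$-translates of a proper holomorphic embedding $\tilde S\to\C^k$ give an equivariant proper embedding $\iota:\tilde S\to E=\C[\Gamma]^k$. Take $k>2n$, and put $N=k|\Gamma|$. A flat bundle with finite holonomy is torsion in the reduced $K$-theory of a finite complex. So for $k$ sufficiently divisible, the bundle $(\tilde S\times E)/\Gamma$ over $S$ is trivial.

The gradient of $|\iota|^2$ has norm at most $2|\iota|$, so it is complete. By (S1), $W$ embeds symplectically into $S$ with the form induced by $\iota$, compatibly with the cover. All approximations below are uniform on a fixed large compact set containing this copy of $W$, or on a fixed ball $B$ containing the image under $\iota$ of the preimage of that set.

\smallskip
\noindent{\it Step 1: an invariant map $F:E\to\C^N$.}
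Choose a holomorphic embedding $j:S\to\C^N$. The normal bundle of $\iota$ descends to $S$. Both it and the normal bundle of $j$ are complements of $TS$ in a trivial bundle, and have rank $>n$. They are therefore isomorphic topologically, and hence holomorphically. Exact sequences of bundles on $S$ split, so there is a holomorphic isomorphism
\[
\Theta:(\tilde S\times E)/\Gamma\to S\times\C^N,\qquad \Theta\circ d\iota=dj.
\]
By Theorem B there is a holomorphic $F:E\to\C^N$ which induces $j$ on $\iota(\tilde S)$ and has differential $\Theta$ there. Averaging makes $F$ invariant. It is a local biholomorphism along $\iota(\tilde S)$.

\smallskip
\noindent{\it Step 2: approximating $j$.}
By (S2), $j$ is approximated by a map $[s_0:\cdots:s_N]$, where the $s_i$ are sections of a large multiple of $D$. Since $N>2n$, a generic perturbation of the sections embeds $Z$ into $\PP^N$. So a smooth $n$-dimensional subvariety $X\subset\PP^N$ contains the image of an approximation $j'$ of $j$.

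\smallskip
\noindent{\it Step 3: approximating $F$.}
The group $\Gamma$ permutes the coordinates of $E$, and hence acts on $(\PP^1)^N\supset E$. Approximate $F$ by an invariant polynomial map. Regard $1$ and its components as invariant sections of $\mathcal O(l,\ldots,l)$, with $l$ a large multiple of $|\Gamma|$. Products of $\Gamma$-translates of sections show that the invariant sections have no base point. A generic invariant perturbation of our $N+1$ sections therefore has no common zero, and defines an invariant morphism $(\PP^1)^N\to\PP^N$.

Let $\varphi(z)=z+O(z^2)$ be an elliptic function for the lattice $\Z[i]$. As $c\to\infty$, the functions $c\,\varphi(z/c)$ converge to $z$ on compact sets. Put $A=E/c\,\Z[i]^N$, and apply this function to each coordinate. For large $c$ the composition
\[
\pi:A\to(\PP^1)^N\to\PP^N
\]
is an invariant morphism which approximates $F$ on $B$.

\smallskip
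\noindent{\it Step 4.}
The locus in $A$ where $\Gamma$ does not act freely has codimension at least $k>n$. By (S3), after a small translation of $X$, the preimage $\pi^{-1}(X)$ is smooth of dimension $n$ and avoids this locus. The inverse function theorem gives a unique $\iota'$ near $\iota$ such that $\pi\circ\iota'$ induces $j'$. It is an equivariant embedding into $\pi^{-1}(X)$. The forms induced by $\iota$ and $\iota'$ have close potentials, so Moser's argument on the quotient gives (b). Let $\tilde M$ be the component of $\pi^{-1}(X)$ containing $\tilde W$.
\end{proof}

Apply this to the cover of \S\ref{sec:close}, and put $M=\tilde M/G$. This is a projective K\"ahler manifold containing $U=U_0$. Its form vanishes on $\pi_2$, because $\pi_2(A)=0$.

\subsection{The Symplectomorphism}
\subsubsection{The graph of a Dehn twist.}\label{sec:twist}
Let $\alpha:[0,\infty)\to[0,\pi]$ be smooth, with $\alpha(r)=\pi-r$ near $0$, $\alpha'<0$ on $[0,1)$, and $\alpha=0$ on $[1,\infty)$. The Dehn twist $T_\delta$ of $T^*S^n$ moves $\xi\neq0$ the distance $\alpha(|\xi|/\delta)$ along its geodesic, and is antipodal on the zero section. It is an $O(n+1)$-equivariant symplectomorphism.

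Sending $\xi$ to the base points of $\xi$ and $T_1\xi$ is a diffeomorphism from $\{|\xi|<1\}$ onto the complement of the diagonal in $S^n\times S^n$. Hence $\Gr T_\delta$ consists of a part of the diagonal of $T^*S^n$, together with $\delta$ times a fixed section of $T^*(S^n\times S^n)$ over this complement. So {\em on compact sets disjoint from the diagonal, $\Gr T_\delta$ converges smoothly to $S^n\times S^n$ as $\delta\to0$.}

\subsubsection{Definition of $f$.}
Replace $V'$ by $V'_s$ in every copy of $U$. Choose a $G$-equivariant Weinstein neighborhood of the resulting sphere $L_0$, depending smoothly on $s\geq0$, and regard $T_\delta$ as a symplectomorphism of $\tilde M$ supported there. Then $T_\delta\circ g$ commutes with $G$. Let $f$ be the induced symplectomorphism of $M$. Its lifts are
\[
f_\sigma=T_\delta\circ g\sigma,\qquad\sigma\in G.
\]

\begin{proposition}\label{prop:transfer}
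Fix a block and a $J_0$ on $U$. Let $s>0$ be small, and let $J$ be close to $J_0$ and regular for the local strips of $(V'_s,V)$. Then for all small $\delta$:

(a) The fixed points of $f$ are nondegenerate points $x_\sigma,y_\sigma$ ($\sigma\in G$), which lie in $m$ distinct exact Nielsen classes $\lc_\sigma$.

(b) There are maps $\kappa_\sigma:K\to\lc_\sigma$ such that $\kappa_\sigma(z)$ is a short path near $z$.

(c) For a suitable regular almost complex structure, the space of all strips in $\lc_\sigma$ is diffeomorphic to the space of local strips of $(V'_s,V)$, preserving the index. Under this identification the map $u\mapsto u(0,\cdot)$ is homotopic, relative to the ends, to $u\mapsto\kappa_\sigma(r(u(0,1)))$.
\end{proposition}
\begin{proof}
{\it Fixed points.} Every path from a point $z$ to $f(z)$ lifts to a path from a point $\tilde z$ to $f_\sigma(\tilde z)$, for a unique $\sigma$. This $\sigma$ is constant on Nielsen classes. The corresponding strips lift to the cover $P=(\tilde M\times\tilde M)/G$ of $M\times\bar M$, with boundary on $(\Gr f_\sigma)/G$ and on the diagonal. We work in $P$.

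Since $g\sigma$ has no fixed points, the closure of a tubular neighborhood $O$ of the diagonal is disjoint from its graph. We identify $O$ with a neighborhood of $\Delta\subset M\times\bar M$. By \S\ref{sec:twist}, on $O$ the graph of $f_\sigma$ converges smoothly to the image of $L_{-1}\times L_0$ as $\delta\to0$. Near its intersection with $\Delta$ this limit is $V'_s\times V$. So $f_\sigma$ contributes exactly two nondegenerate fixed points, near $x$ and $y$.

For $z\in K$, let $\kappa_\sigma(z)$ be the shortest path from the graph of $f_\sigma$ to $(z,z)$. Since $K$ is connected, the two fixed points lie in one class $\lc_\sigma$, and (b) holds.

\smallskip
\noindent{\it Exactness.} Put $\gamma=g\sigma$, and let $\hat M\subset E$ be the preimage of $\tilde M$. The twist lifts to a map $\hat T$ of $\hat M$ which is supported in the lattice translates of $B$ and commutes with the lattice. Since $\gamma B=B$, the paths in $\lc_\sigma$ lift to paths from a point $z$ to $\hat T\gamma z$. A multiple of any loop in $\lc_\sigma$ therefore lifts to a map $u:\R\times[0,1]\to\hat M$ with
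\[
u(a,1)=\hat T\gamma\, u(a,0),\qquad u(a+1,t)=u(a,t)+w,
\]
where $w$ is a lattice vector. The sphere $L_0$ has codimension $n\geq3$. After a homotopy of the loop we may thus assume that $\gamma u(\cdot,0)$ avoids the support of $\hat T$. Then $u(a,1)=\gamma u(a,0)$, and hence $\gamma w=w$.

Apply Stokes' theorem on $[0,1]^2$ to the radial primitive of $\omega$, which is $\gamma$-invariant. The sides $t=0,1$ cancel. The other two contribute
\[
\pm\tfrac12\,\omega\bigl(w,\gamma u(0,0)-u(0,0)\bigr)=0 .
\]
This proves (a).

\smallskip
\noindent{\it Strips.} By exactness, the action difference of $x_\sigma$ and $y_\sigma$ may be computed along the image under $\kappa_\sigma$ of a path in $K$. It therefore tends to $0$ as $(s,\delta)\to0$. Every strip in $\lc_\sigma$ has this energy. By Lemma \ref{lem:conf}, applied to the pair $(V'\times V,\Delta)$, all of them are local.

Near $K$, use the almost complex structure $J_{t/2}\oplus(-J_{1-t/2})$. Folding along $t=\frac12$ identifies the local strips of $(V'_s,V)$ with those of $(V'_s\times V,\Delta)$, and preserves regularity. There are only two generators and the action is single valued, so these strips cannot break. They form a compact regular space modulo translation. For fixed $s$, Gromov compactness and the implicit function theorem now give (c) for all small $\delta$.
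\end{proof}

\section{A Block with Prescribed Torsion.}
\subsection{The Construction}
Let $n\geq7$ be odd, and let $v\in\Z[G]$ be a unit.

\subsubsection{The function.}
Let $Q\subset\R^{n-1}$ be a regular neighborhood of the complex $S^1\cup_m D^2$, so that $\pi_1Q=G$. Attach a trivial 2-handle to $Q\times I$, and then a 3-handle with incidence number $v$, as in \cite[\S11]{Mi}. The resulting cobordism $V$ retracts onto $Q$. It has a Morse function $h:V\to[-1,1]$ with two critical points $x,y$, with values in $(-\frac12,\frac12)$, whose Morse differential over $\Z[G]$ is $v$. On a collar of the side $\p Q\times[-1,1]$, the function $h$ is the second projection.

Let $\psi:[-1,1]\to[-1,1]$ vanish on $[-\frac12,\frac12]$, have positive derivative elsewhere, and be the identity near $\pm1$. Let $\beta:V\to[0,1]$ be a monotone function of the collar coordinate, equal to $1$ near the side and to $0$ off the collar. Put
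\[
h_0=(1-\beta)\,\psi(h)+\beta h,\qquad h_s=(1-s)h_0+sh .
\]
All the $h_s$ agree with $h$ near $\p V$. For $0<s\leq1$ the critical points of $h_s$ are $x$ and $y$, and they are nondegenerate. The critical set of $h_0$ is $K=\{\beta=0,\ |h|\leq\frac12\}$, a smaller copy of $V$.

\subsubsection{The Weinstein domain.}
Near the side of $V$, take the vector field $h\p_h$ plus the outward collar field. Near the top and bottom, take $h\p_h$. Patching these and rounding the corners, we obtain an outward field $X$ near $\p V$ with $Xh=h$. Attach an end $\p V\times[0,\infty)$ with $X=\p_r$, and extend $h_s$ to it as $e^rh|_{\p V}$. This creates no critical points.

Choose a metric which is cylindrical on the end, and an exhausting Morse function $\phi$ equal to $r$ there. Let $X'$ be a gradient-like field for $\phi$ with $|\nabla X'|<1$ which equals $\p_r$ for large $r$. One obtains it from a small gradient-like field by increasing its length slowly along the end.

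On the cotangent bundle, let $Z$ be the sum of $p\p_p$ and the cotangent lift of $X'$. It is a Liouville field, and is gradient-like for $|p|^2+\phi$. For large $r$ it is tangent to the zero section, and also to $\Gr(dh)$, since $X'h=h$. Let $U$ be a large sublevel set of $|p|^2+\phi$. The parts of the zero section and of $\Gr(dh_s)$ in $U$ are diffeomorphic to $V$. They give items 1 and 3 of Definition \ref{def:block}.

\subsubsection{The embeddings.}
Choose a map $V\to S^n/G$ inducing the identity of $G$. Since $m$ is odd, every real vector bundle over $V\simeq S^1\cup_mD^2$ of rank at least three is trivial. By Hirsch's theorem, the map is homotopic to an immersion. The manifold $V$ is a regular neighborhood of a 3-complex, and $n>6$. General position therefore gives two disjoint embeddings of $V$ in this homotopy class. With the universal cover of $U$, this is item 2.

\subsection{Proof of Theorem \ref{thm:B}}
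Choose a metric on $V$ which is a product near the side. For each small $s$, perturb it slightly in the interior so that $h_s$ is Morse--Smale, and let $J$ be as in \S\ref{sec:floer}. These structures converge to a $J_0$ as $s\to0$. The local strips are the gradient lines from $x$ to $y$. Their count in $\Z[\pi_1K]=\Z[G]$ is $v$ up to $\pm G$, because $G$ has no nontrivial sign character.

Apply Proposition \ref{prop:transfer}. Evaluation at $t=0$ and the cover $\tilde M\to M$ give a homomorphism $\pi_1\lc_\sigma\to G$ which is left inverse to $(\kappa_\sigma)_*$. After rescaling the basis by trivial units, the differential in $\lc_\sigma$ is $(\kappa_\sigma)_*v$.

Suppose that $v\notin\pm G$. If $|\chi(v)|=1$ for all characters $\chi$ of $G$, then $v$ has finite order by Kronecker's theorem. But by Higman's theorem, the units of finite order in $\Z[G]$ are $\pm G$. So $|\chi(v)|\neq1$ for some $\chi$. Pull $\chi$ back to $\pi_1\lc_\sigma$, and take $e$ constant. Then $|\tau_0|=|\chi(v)|^{\pm1}\neq1$. By Proposition \ref{prop:inv}, no hamiltonian isotopy removes all fixed points from $\lc_\sigma$. The fixed point indices in $\lc_\sigma$ sum to zero, so there are at least two fixed points in it if they are nondegenerate.\qed

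\section{A Block with Trivial Torsion Which Cannot Be Cancelled.}
Let $d\equiv3\pmod4$ and $k=n-d\geq d$. The set $K$ will be a $d$-sphere with an arc attached at its poles. After perturbation, the arc carries the Floer differential, and the sphere carries the strips of index $d$.

\subsection{The Construction}
\subsubsection{A conical pair.}
Let $\ell:S^d\to[-1,1]$ be the height function, with maximum $x$ and minimum $y$. Write points of $S^d\times\R^k$ as $(z,w)$, where $w=(w_1,w_2,w'')$, and identify $S^d$ with $S^d\times\{0\}$. The function
\[
h^\flat=-(1-\ell(z))\,w_1^2+(1+\ell(z))\,w_2^2+|w''|^2
\]
is homogeneous of degree two in $w$. Its critical set is the union of $S^d$, the $w_1$-axis over $x$, and the $w_2$-axis over $y$. Along these axes it is Morse--Bott where $w\neq0$.

We cut off the negative half-axes. Let $c(t)$ vanish for $t\geq-1$, with $c'<0$ for $t<-1$ and $c(t)=t^2$ for $t\leq-2$. Let $\beta_x,\beta_y$ be cutoff functions, homogeneous of degree zero in $w$. Each equals $1$ near the respective negative half-axis, and is supported in a small conical neighborhood of it. For small $\nu>0$ put
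\[
h_0=h^\flat-\nu\,c(w_1)\beta_x+\nu\,c(w_2)\beta_y .
\]
Where the modification is nonzero and a cutoff function is not locally constant, $dh^\flat$ is bounded away from zero after scaling to $|w|=1$. So no critical points are created there. Where a cutoff function equals $1$, critical points must lie on the axis. Hence the critical set of $h_0$ consists of $S^d$ and the parts $w_1\geq-1$, $w_2\geq-1$ of the two axes. The function $h_0$ is homogeneous for $|w|\geq3$.

Give $T^*(S^d\times\R^k)=T^*S^d\times\C^k$ the product of the standard Liouville fields. For $|w|\geq3$ this field is tangent to the zero section and to $\Gr(dh_0)$. A large sublevel set of $|p|^2+|w|^2$ is a Weinstein domain, after a perturbation near $S^d$. It meets each of the two lagrangians in a copy of $S^d\times D^k$. Their legendrian boundaries meet in two points, where their tangent spaces are transverse in the contact hyperplane.

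\subsubsection{Attaching a handle.}
Near each of these points, view the legendrians as the 1-jets of $0$ and of a function with a nondegenerate critical point. The Morse lemma and a linear symplectic map give a Darboux chart $\C^{n-1}\times\R$ in which they are $\R^{n-1}$ and $i\R^{n-1}$. Attach a Weinstein 1-handle, modeled on $T^*I\times\C^{n-1}$, by means of these charts. The lagrangians extend across it as $I\times\R^{n-1}$ and $I\times i\R^{n-1}$.

Call the results $U,V,V'$. The boundaries of $V$ and $V'$ are now disjoint, and
\[
K=V\cap V'=S^d\cup\Xi .
\]
Here $\Xi$ is an arc. It starts at the point $w_1=-1$ over $x$, passes through $x$, the handle and $y$, and ends at the point $w_2=-1$ over $y$. Between $x$ and $y$ the intersection is clean along $\Xi$. Composing one chart with a reflection if necessary, we make $V$ orientable.

\subsubsection{A two parameter perturbation.}
We define closed 1-forms $\eta_1,\eta_2$ near $K$. Where $|w|\leq3$, they are the pullbacks from the base of
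\[
\eta_1=d(w_2^2-w_1^2),\qquad\eta_2=d\ell .
\]
Extend $\eta_1$ along the rest of $\Xi$ so that it is negative on the arc from $x$ to $y$. Extend $\eta_2$ by cutting off the function $\ell-1$ along the axis over $x$, and $\ell+1$ along the axis over $y$. These functions vanish to second order on the axes, so $\eta_2$ vanishes at all points of $\Xi$.

For small $a,b\geq0$, let $V'_{a,b}$ be the image of $V'$, near $K$, under the time one flow of the symplectic vector field dual to $a\eta_1+b\eta_2$. We choose the sign so that, for $|w|\leq3$, it is the graph of the differential of
\begin{equation}\label{hab}
h_{a,b}=h_0+a(w_2^2-w_1^2)+b\ell .
\end{equation}
We claim that near $K$, for small $a,b>0$,
\begin{equation}\label{ints}
V\cap V'_{a,0}=S^d,\qquad V\cap V'_{0,b}=\Xi,\qquad V\cap V'_{a,b}=\{x,y\}.
\end{equation}
For $|w|\leq3$ this follows by differentiating (\ref{hab}). On the rest of $\Xi$, the flow of $\eta_2$ fixes $\Xi$ and preserves cleanness. The perturbation by $a\eta_1$ then removes the intersection there, since $\eta_1|_\Xi\neq0$. The critical points $x,y$ of $h_{a,b}$ are nondegenerate, of Morse indices $d+1$ and $1$.

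There is also an arbitrarily small perturbation of $V'_{0,b}$ near $\Xi$ which is disjoint from $V$. It is generated by a function with positive derivative along $\Xi$ which, for $|w|\leq3$, equals $w_1$ near the axis over $x$, and $-w_2$ plus a constant near the axis over $y$. Beyond the ends of $\Xi$, the terms $-\nu c(w_1)$ and $\nu c(w_2)$ increase in the same direction as this function. So no intersection point remains.

It follows that $x$ and $y$ have opposite intersection signs when orientations are transported along $\Xi$. The same holds along $S^d$, since $d$ is odd. Hence $V'$ is orientable as well.

\subsection{Counting the Local Strips}
Let $A_0$ be the class of the path from $x$ to $y$ in $\Xi$, and $A_1$ that of a path in $S^d$. The loop $A_1-A_0$ generates $\pi_1K=\Z$. The area of a class is the integral of $-(a\eta_1+b\eta_2)$ over it. Thus
\[
\op{area}(A_0)=\lambda a,\qquad\op{area}(A_1)=2b,
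\]
for a constant $\lambda>0$. Fix any $J_0$ on $U$.

\begin{lemma}\label{lem:count}
Let $a,b>0$ be small, and let $J$ be regular and close to $J_0$.

(a) $A_0$ has index $1$ and $A_1$ has index $d$.

(b) The signed count of local strips of $(V'_{a,b},V)$ in the class $A_0$ is $\pm1$.

(c) If $2b\leq\lambda a$, the local strips in the class $A_1$ form a compact space modulo translation, and their swept class is $\pm[S^d]$.
\end{lemma}
\begin{proof}
We compute in two limiting regimes, and then move the parameters.

Fix $b$, and let $a\to0$. By (\ref{ints}) and Lemma \ref{lem:conf}, the strips in the class $A_0$ are the local strips for $\Xi$. The local Floer homology of $\Xi$ over $\Z$ vanishes, since a small perturbation removes $\Xi$. So $A_0$ has index $1$, and (b) holds in this regime.

Fix $a$, and let $b\to0$. Now the strips in the class $A_1$ are the local strips for $S^d$. These cannot break, so we may change $J$ along a fixed path without changing their swept class. Take the structure of \S\ref{sec:floer} for the function (\ref{hab}) and the product metric. Near $S^d$, the gradient flow expands or contracts each coordinate of $w$. Hence the gradient lines from $x$ to $y$ are the meridians of $S^d$, and they are transversely cut out. So $A_1$ has index $d$, and (c) holds in this regime.

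Now move $(a,b,J)$ along a generic path, with $a,b>0$ small and $J$ near $J_0$. By Lemma \ref{lem:conf}, the strips in the classes $A_0,A_1$ stay local for $K$. Every local strip occurring along the path has nonnegative index. A broken strip from $x$ to $y$ contains a piece which does not run from $x$ to $y$. By (a), the possibilities for such a piece are:
\[
\begin{array}{c|c|c|c}
\text{ends}&\text{class}&\text{index}&\text{area}\\ \hline
x\to x,\ y\to y& j(A_1-A_0),\ j\geq0& j(d-1)& j(2b-\lambda a)\\
y\to x& j(A_1-A_0)-A_0,\ j\geq1& j(d-1)-1& j(2b-\lambda a)-\lambda a
\end{array}
\]
A broken strip of total index $1$ has a piece of index $0$. Pieces from $x$ to $y$ have odd index, so this piece has $j=0$ in the first row. It then has zero area, which is impossible. So the count in (b) is constant along the path.

If $2b\leq\lambda a$ along the path, then no area in the table is positive. So the strips in the class $A_1$ never break, and their swept class is constant. This proves (c).
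\end{proof}

When $2b=\lambda a$, the form $a\eta_1+b\eta_2$ is exact near $K$. Cutting off a primitive extends $V'_{s,\lambda s/2}$ to a hamiltonian isotopy $V'_s$ supported near $K$. For small $s$ this creates no further intersections. We now have items 1 and 3 of Definition \ref{def:block}.

For item 2, take the trivial $G$-cover. Each of $V,V'$ is $S^d\times D^k$ with an orientable 1-handle attached. So there are embeddings $i$ of $V$ and $i'$ of $V'$ into disjoint small balls in $S^n/G$. The normal framing of $i'(S^d)$ can be prescribed arbitrarily. We use this freedom next.

\subsection{Detecting the Sphere in the Loop Space}
Choose a symplectic connection on $TM$, and a symplectic complement of $TM$ in a trivial bundle of large rank $2N$. For $\gamma\in\lc_\sigma$, compose $df_{\gamma(0)}$ with parallel transport backwards along $\gamma$. Extend the resulting automorphism of $T_{\gamma(0)}M$ by the identity of the complement. This defines a map
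\[
\op{hol}:\lc_\sigma\to Sp(2N)\simeq U(N).
\]
The group $U(N)$ is rationally a product of odd spheres, and $\pi_dU(N)=\Z$. So there is a smooth map $Sp(2N)\to S^d$ which is injective on $\pi_d$. Let $e$ be its composition with $\op{hol}$.

\begin{lemma}\label{lem:deg}
The embedding $i'$ can be chosen so that $e\circ\kappa_\sigma:S^d\to S^d$ has nonzero degree for every $\sigma$.
\end{lemma}
\begin{proof}
Lift to $\tilde M$, and trivialize $T\tilde M$ over the Weinstein neighborhood of $L_0$. This is possible because $TS^n\otimes\C$ is trivial. The paths $\kappa_\sigma(z)$ are short. So the class of $\op{hol}\circ\kappa_\sigma$ in $\pi_dU(N)$ is that of the matrix of $df_\sigma=dT_\delta\circ d(g\sigma)$ along their initial points.

The matrix of $dT_\delta$ is defined on the whole neighborhood, and $\pi_dS^n=0$. So it contributes nothing. We are left with the class of $d(g\sigma)$ along $S^d$, which may be computed at $s=0$.

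Under $L_0\cong S^n$, the inclusion of $V$ is a lift of $i$, and the restriction of $g\sigma$ to $V'$ is a lift of $i'$. Along $S^d$ we thus have, up to homotopy,
\[
d(g\sigma)=(di'\otimes\C)\circ\vartheta\circ(di\otimes\C)^{-1},
\]
where $\vartheta:TV\otimes\C\cong TU\cong TV'\otimes\C$ depends only on $(U,V,V')$. The embeddings have their images in balls. So the class is independent of $\sigma$, of the trivialization, and of the choice of $M$.

Changing the framing of $i'(S^d)$ by an element of $\pi_dSO(k)$ changes the class by its complexification in $\pi_dU(N)$. Write $d=4j-1$. Since $k\geq2j+1$, the Pontryagin class $p_j$ is nonzero on $\pi_{4j}BSO(k)$. Hence the complexification map is nonzero, and some framing gives a nonzero class.
\end{proof}

\subsection{Proof of Theorem \ref{thm:A}}
Choose $i'$ as in Lemma \ref{lem:deg}, and apply Proposition \ref{prop:transfer}. This gives $M$, $f$ and part (a).

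By exactness, all strips in $\lc_\sigma$ run from $x_\sigma$ to $y_\sigma$. They correspond to local strips in the classes $A_0+j(A_1-A_0)$, which have index $1+j(d-1)$. Those of index $1$ all lie in one homotopy class, and their count is $\pm1$ by Lemma \ref{lem:count}(b). This proves part (b).

For part (c), take $\chi$ trivial and $e$ as above. By Proposition \ref{prop:transfer}(c) and Lemma \ref{lem:count}(c), the strips of index $d$ sweep out the cycle $\pm(\kappa_\sigma)_*[S^d]$ in $\lc_\sigma$. Hence, for almost every $\theta$,
\[
Dx_\sigma=\pm(1+q\varepsilon)\,y_\sigma,\qquad q=\pm\deg(e\circ\kappa_\sigma|_{S^d})\neq0 .
\]
So $\tau_1=\pm q\neq0$. By Proposition \ref{prop:inv}, every symplectomorphism hamiltonian isotopic to $f$ has a fixed point in each of the $m$ classes $\lc_\sigma$. The fixed point indices in each class sum to zero, so each class contains at least two fixed points if they are nondegenerate.\qed

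\end{document}
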